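\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]

\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\bT{\mathbb{T}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cT{\mathcal{T}}
\newcommand\jp{\langle p\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\mysection}[1]{\section{#1}\setcounter{equation}{0}}

\begin{document}

\title[Fully nonlinear SPDEs]
{On classical solvability of fully nonlinear SPDEs
with nonlinear gradient noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Evans--Krylov theorem for uniformly parabolic SPDEs
$du=F(D^{2}u,Du,x)\,dt+H^{k}(Du,x)\circ dw^{k}_{t}$ on the torus, with
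$F$ convex in $D^{2}u$ and $H^{k}$ nonlinear in $Du$. Lipschitz initial
data give rise to unique global solutions of class $C^{2+\alpha}$ in $x$.
The noise need not be small or commutative. The underlying gradient
estimate fails for some nonrandom paths having the modulus of continuity
of the Wiener process.
\end{abstract}

\maketitle

\mysection{Introduction}

Estimates for linear equations with rough coefficients are valued largely
for what they say about nonlinear equations. In the deterministic theory
the Krylov--Safonov estimate \cite{KS} led to the theorems of Evans
\cite{Ev} and Krylov \cite{Kr82}, by which uniformly elliptic and
parabolic equations that are convex in the second-order derivatives have
classical solutions. The aim of this article is to prove such a theorem
for SPDEs whose noise term is a nonlinear function of the gradient.

The linear $L_{p}$-theory of SPDEs goes back to \cite{Kr99}. In
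\cite{Kr08}, which is our starting point, Krylov allowed the leading
coefficients of the deterministic part to be in VMO, but required the
coefficients $\sigma^{ik}$ of the noise $\sigma^{ik}D_{i}u\,dw^{k}_{t}$ to
be continuous in $x$. If the noise is $H^{k}(Du)\,dw^{k}_{t}$, then
linearization gives $\sigma^{ik}=H^{k}_{p_{i}}(Du)$, and the continuity of
$\sigma$ is exactly what has to be proved. For linear divergence form
equations with measurable coefficients, continuity at each fixed point is
established in \cite{DG}. H\"older continuity is proved in \cite{ASV} for
$\sigma\in C^{3+\varepsilon}$, and nonlinear transport noise is listed
there among the open directions.

A different approach is due to Lions and Souganidis \cite{LS98},
\cite{LS00} (see also \cite{So}). For $H^{k}$ independent of $x$ they
construct continuous ``stochastic viscosity'' solutions, even of
degenerate equations. Dependence on $x$ is much harder in that theory. It
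has been treated in special cases, such as $H^{k}$ linear in $Du$
\cite{CFO}, or one path and a quadratic Hamiltonian \cite{FGLS}. Classical
solutions are constructed locally in time in \cite{BKMZ}. One-sided bounds
on $D^{2}u$ for $H=|Du|^{2}/2$ are found in \cite{GG}, and $W^{2}_{2}$
solutions of the stochastic mean curvature flow of graphs in \cite{DHR}.
We know of no earlier general result giving continuity of $Du$ at all
times for nonlinear $H^{k}$, even if the deterministic part is the
Laplacian.

We show that for uniformly parabolic convex equations the stochastic
viscosity solutions are classical It\^o solutions. We also obtain global
well-posedness for Hamiltonians that depend on $x$, are nonlinear in $Du$,
and are driven by several Wiener processes.

The main difficulty is that the problem is critical. The dilation
$u\to r^{-1}u(r^{2}t,rx)$ preserves both the Lipschitz constant and the law
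of the noise, so the nonlinearity does not weaken on small scales. We work
in the space of jets $(x,Du,u)$ and use test functions that are constant
along the stochastic characteristics. They do not feel the noise, and they
remain usable after the characteristics cross. By including the value of
$u$ among their arguments we prove the following. If $Du$ is nearly extreme
at one point, then somewhat earlier $u$ was nearly affine with that slope.
This cannot happen for two opposite extremes, so the range of $Du$ shrinks.
Neither the Aleksandrov nor the Krylov--Safonov estimate is used in this
step.

Several ingredients are borrowed. Stochastic characteristics come from
\cite{Ku} and \cite{LS98}. Convex functions of the gradient were used as
subsolutions by Bernstein and by Ladyzhenskaya and Ural'tseva; our choice
resembles the one in \cite{JS}. Working only with small test functions is
in the spirit of \cite{Sa}. Counting the scales on which a Wiener path is
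well behaved is Krylov's square root law \cite{Kr03}.

Let $(\Omega,\cF,P)$ be a complete probability space with a complete
filtration $\{\cF_{t}\}$, and let $w=(w^{1},...,w^{d_{1}})$ be a Wiener
process relative to it. We fix an integer $T\geq1$, and on
$[0,T]\times\bT^{d}$, where $\bT^{d}=\bR^{d}/\bZ^{d}$, consider the
Stratonovich equation
\begin{equation}\label{main}
du=F(D^{2}u,Du,x)\,dt+H^{k}(Du,x)\circ dw^{k}_{t}.
\end{equation}
Repeated indices are summed. We do not treat dependence of $F$ and $H$ on
$u$ or infinitely many Wiener processes. Our estimates are pathwise, and we
make no claims about moments.

\mysection{Main results}

Let $\bS$ be the set of symmetric $d\times d$ matrices and put
$\jp=(1+|p|^{2})^{1/2}$. Functions on $\bT^{d}$ are regarded as periodic
functions on $\bR^{d}$. The oscillation of a function on a set is the
diameter of its range.

\begin{assumption}\label{A1}
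(i) The functions $H^{k}(p,x)$ are infinitely differentiable on
$\bR^{d}\times\bT^{d}$.

(ii) For every $L$ there are $\delta\in(0,1]$ and $K$ such that for
$|p|,|p'|\leq L$, $M,B\in\bS$, $B\geq0$, and all $x,x'$
\begin{equation}\label{ell}
\delta\tr B\leq F(M+B,p,x)-F(M,p,x)\leq\delta^{-1}\tr B,\quad
|F(0,p,x)|\leq K,
\end{equation}
$$
|F(M,p,x)-F(M,p',x')|\leq K(1+|M|)(|p-p'|+|x-x'|).
$$

(iii) The function $F$ is convex in $M$.
\end{assumption}

The concave case reduces to this one by changing the sign of $u$. The next
assumption serves only to bound $|Du|$.

\begin{assumption}\label{A2}
One of the following holds.

(a) The functions $F$ and $H^{k}$ are independent of $x$.

(b) The constant $\delta$ is independent of $L$, and for some constants
$K'$, $K_{lm}$
$$
|F_{x}|\leq K'(\jp+|M|),\quad |F_{p}|\leq K'(1+|M|/\jp)\quad\text{(a.e.)},
$$
$$
|D^{l}_{p}D^{m}_{x}H^{k}|\leq K_{lm}\jp^{1-l},\quad l,m\geq0.
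$$
\end{assumption}

In case (a) the growth of $H^{k}$ is arbitrary. Case (b) includes Bellman
operators with uniformly bounded and Lipschitz coefficients, together with
$H^{k}=\sigma^{ik}(x)p_{i}+\nu^{k}(x)\jp$ for any smooth $\sigma,\nu$.

The It\^o form of \eqref{main} is
\begin{equation}\label{ito}
du=\hat F(D^{2}u,Du,x)\,dt+H^{k}(Du,x)\,dw^{k}_{t},
\end{equation}
$$
\hat F(M,p,x)=F(M,p,x)+\tfrac12H^{k}_{p_{i}}H^{k}_{p_{j}}M_{ij}
+\tfrac12H^{k}_{p_{i}}H^{k}_{x^{i}}.
$$
Thus \eqref{ell} is the stochastic parabolicity condition of \cite{Kr08}
for the linearization of \eqref{ito}. By a {\em solution\/} we mean an
adapted random field $u$ with two properties. First, almost surely $u$ is
continuous on $[0,T]\times\bT^{d}$, and $Du$, $D^{2}u$ are continuous on
$(0,T]\times\bT^{d}$. Second, for each $x$, equation \eqref{ito} holds on
every $[s,T]$, $s>0$.

Let $w^{n}$, $n\geq1$, be the piecewise linear interpolation of $w$ with
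nodes $4^{-n}\bZ$. For a piecewise linear path $W$ we also consider the
equation
\begin{equation}\label{det}
\partial_{t}u=F(D^{2}u,Du,x)+H^{k}(Du,x)\dot W^{k}_{t}.
\end{equation}

\begin{theorem}\label{T1}
Let Assumptions \ref{A1} and \ref{A2} hold and let $u_{0}$ be a Lipschitz
function on $\bT^{d}$.

(i) Equation \eqref{main} has a unique solution $u$ with initial value
$u_{0}$.

(ii) There is a nonrandom $\alpha=\alpha(d,\delta)>0$ such that almost
surely $Du$ is bounded and, for every $s>0$, there is a random $N<\infty$
for which
\begin{equation}\label{c2a}
|D^{2}u(t,x)-D^{2}u(t',x')|\leq N(|x-x'|^{\alpha}+|t-t'|^{\alpha/3}),
\quad t,t'\in[s,T].
\end{equation}
In case (a), $\delta$ corresponds to $L=\sup|Du_{0}|+2$.

(iii) If $F\in C^{\infty}$, then almost surely $u(t,\cdot)\in C^{\infty}$
for all $t\in(0,T]$.

(iv) Equation \eqref{det} with $W=w^{n}$ and initial value $u_{0}$ has a
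unique classical solution. Almost surely these solutions converge to $u$
uniformly on $[0,T]\times\bT^{d}$, and their first two derivatives in $x$
converge uniformly on $[s,T]\times\bT^{d}$ for every $s>0$.
\end{theorem}

In case (a) the solution of Lions and Souganidis is the limit of the
approximations in (iv). It is therefore a classical solution. Here is an
example covered by case (a).

\begin{corollary}
In any dimension and for any $c\in\bR$, the stochastic mean curvature flow
$$
du=\Big(\Delta u-\frac{D_{i}uD_{j}uD_{ij}u}{1+|Du|^{2}}\Big)dt
+c\sqrt{1+|Du|^{2}}\circ dw^{1}_{t}
$$
of a periodic Lipschitz graph almost surely is smooth in $x$ at all
positive times.
\end{corollary}

Theorem \ref{T1} rests on deterministic estimates. For a piecewise linear
path $W$ and a continuous path $V$ on $[0,T]$ set
$$
\|W\|_{\beta}=\sup_{s<t}(t-s)^{-\beta}\Big(|W_{t}-W_{s}|
+\Big|\int_{s}^{t}(W_{r}-W_{s})\otimes dW_{r}\Big|^{1/2}\Big),
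$$
$$
\omega_{j}(V,t)=2^{j}\osc_{[(t-4^{-j})_{+},\,t]}V.
$$
We assume that, for all $\beta\in(1/3,1/2)$, $t\in[0,T]$, and $m\geq1$,
\begin{equation}\label{path}
\|W\|_{\beta}\leq\Lambda(\beta),\qquad
\sum_{j=1}^{m}\omega_{j}(W,t)\leq K_{0}m+\Lambda_{0},
\end{equation}
where $K_{0}\geq1$. By a smooth solution of \eqref{det} we mean a
continuous function that is a $C^{\infty}$ solution on each closed interval
of linearity of $W$.

\begin{theorem}\label{T2}
Let $F$ be smooth and let Assumption \ref{A1} (i), (ii) and \eqref{path}
hold. Let $u$ be a smooth solution of \eqref{det} on $[0,T']$, $T'\leq T$,
with $|Du|\leq L$. Take $\delta,K$ corresponding to $L+1$, and let
$s\in(0,T')$.

(i) There is $\gamma=\gamma(d,d_{1},\delta,K,L,H,K_{0})\in(0,1)$ such that
$$
|Du(t,x)-Du(t',x')|\leq N(|x-x'|+|t-t'|^{1/2})^{\gamma},
\quad t,t'\in[s,T'].
$$

(ii) If $F$ is convex in $M$, then $|D^{2}u|\leq N$ and \eqref{c2a} holds
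for $t,t'\in[s,T']$, with $\alpha=\alpha(d,\delta)$.

Here $N$ depends only on the parameters listed in (i) and on $s$, $T$,
$\Lambda(\cdot)$, $\Lambda_{0}$.
\end{theorem}

Section \ref{S3} collects facts about Wiener paths and characteristics and
contains the proof of uniqueness. The two parts of Theorem \ref{T2} are
proved in Sections \ref{S4} and \ref{S5}, and Theorem \ref{T1} in Section
\ref{S6}.

The second condition in \eqref{path} cannot be replaced with L\'evy's
modulus of continuity.

\begin{theorem}\label{T3}
There are $S>0$ and a real-valued path $W$ on $[0,S]$, smooth on $[0,S)$
and with modulus of continuity $N(h\log(1/h))^{1/2}$, with the following
property. For some smooth initial value on $\bT^{1}$, the solution of
$\partial_{t}u=u_{xx}+\frac12u_{x}^{2}\dot W$ has derivatives
$u_{x}(t,\cdot)$, $t<S$, that are not equicontinuous.
\end{theorem}

Proof. Let $S<1/e$ be small. Put $h=S-t$,
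$\dot W=(h^{-1}\log(1/h))^{1/2}$, and $\varepsilon=8/\dot W$. Then
$$
\kappa:=\varepsilon|\varepsilon'|\leq64/\log(1/h),\qquad
\kappa/\varepsilon^{2}\leq1/h.
$$
The function $v=u_{x}$ satisfies $v_{t}=v_{xx}+\dot Wvv_{x}$. If
$v(0,x)=C\sin2\pi x$, then $v$ is odd and vanishes at $x=0$ and $x=1/2$.

On $[0,1/2]$ put $\underline v=A(t)f(\xi)-2x$, where $f=\tanh$,
$\xi=x/\varepsilon$, and $1/2\leq A\leq1$. Using $f''=-2ff'$,
$\xi f'\leq f$, and $\xi\leq(1+\xi)f$, we get
$$
\underline v_{t}-\underline v_{xx}-\dot W\underline v\,\underline v_{x}
\leq f\big[A'+4\dot WA+A\varepsilon^{-2}f'\,(\kappa(1+\xi)-2)\big].
$$
The last term in the brackets is positive only if $1+\xi>\log(1/h)/32$. In
that case $(1+\xi)f'\leq Ne^{-\xi}\leq Nh^{1/32}$, so this term is at most
$NAh^{-31/32}$.

Define $A$ by $A(0)=1$ and $A'=-(4\dot W+Nh^{-31/32})A$. If $S$ is small,
then $A\geq1/2$, and $\underline v$ is a subsolution. For large $C$ it lies
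below $v$ on the parabolic boundary. Hence
$\liminf_{t\uparrow S}v(t,x)\geq1/2-2x$ for $0<x<1/2$, whereas $v(t,0)=0$.
The theorem is proved.

\mysection{Characteristics and uniqueness}\label{S3}

We begin with uniqueness, which is a consequence of the following
comparison principle.

\begin{lemma}\label{uniq}
Let Assumption \ref{A1} hold and let $u,v$ be solutions of \eqref{main}.
Then almost surely $\max_{x}(u-v)(t,x)$ is nonincreasing in $t$.
\end{lemma}

Proof. Write $h=u-v$ and $dh=f\,dt+g^{k}\,dw^{k}_{t}$, where
$$
g^{k}=\sigma^{k}\cdot Dh,\qquad
\sigma^{k}=\int_{0}^{1}H^{k}_{p}(Dv+\theta Dh,x)\,d\theta.
$$
The functions $f$, $g^{k}$, and
$\tilde f=f-\frac12\operatorname{div}(g^{k}\sigma^{k})$ are continuous for
$t>0$. At a maximum point of $h(t,\cdot)$ we have $Du=Dv$ and
$D^{2}h\leq0$. Therefore at such a point $g^{k}=0$ and
$$
\tilde f=F(D^{2}u,Du,x)-F(D^{2}v,Du,x)\leq0.
$$

Let $m_{n}=n^{-1}\log\int e^{nh}dx$, and let $\mu_{n}$ be the probability
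measure proportional to $e^{nh}dx$. Integration by parts gives
$n\int g^{k}g^{k}d\mu_{n}=-\int\operatorname{div}(g^{k}\sigma^{k})d\mu_{n}$.
By It\^o's formula, for $0<s<t$,
$$
m_{n}(t)-m_{n}(s)\leq\int_{s}^{t}\!\int\tilde f\,d\mu_{n}\,dr
+\int_{s}^{t}\!\int g^{k}\,d\mu_{n}\,dw^{k}_{r}.
$$
As $n\to\infty$, we have $m_{n}\to\max h$, and $\mu_{n}$ concentrates on
the set of maximum points. The integrands are bounded on $[s,T]$ for each
$\omega$. Hence the upper limit of the first integral is nonpositive and
the second one tends to zero in probability. It remains to use the
continuity of $h$. The lemma is proved.

Next we check \eqref{path}. Its second part is a variant of the square root
law of \cite{Kr03}.

\begin{lemma}\label{sqrt}
There is $K_{0}=K_{0}(d_{1})$ such that almost surely the paths $w^{n}$
satisfy \eqref{path} with $\Lambda(\beta)$ and $\Lambda_{0}$ independent of
$n$.
\end{lemma}

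Proof. Almost surely, for every $\beta\in(1/3,1/2)$, the paths $w^{n}$ with
their iterated integrals converge in the $\beta$-H\"older rough path metric
(see \cite[Chapter 3]{FH}). This gives the first part of \eqref{path}.

Extend $w$ to a two-sided Wiener process and fix $t$ and $m$. Let $a_{i}$,
$0\leq i<m$, be $2^{i}$ times the oscillation of $w$ on
$[t-4^{-i},t-4^{-i-1}]$, and let $a_{m}$ be $2^{m}$ times its oscillation
on $[t-4^{-m},t]$. These variables are independent and
$Ee^{2a_{i}}\leq N(d_{1})$. Also
$\omega_{j}(w,t)\leq\sum_{i=j}^{m}2^{j-i}a_{i}$, so that
$\sum_{j=0}^{m}\omega_{j}(w,t)\leq2\sum_{i}a_{i}$. For
$K_{1}=K_{1}(d_{1})$ large, this sum exceeds $K_{1}m$ with probability at
most $8^{-m}$. By the Borel--Cantelli lemma, almost surely there is
$\Lambda_{1}$ such that
$$
\sum_{j=0}^{m}\omega_{j}(w,t')\leq K_{1}m+\Lambda_{1}
\quad\text{for all }m\geq1,\ t'\in4^{-m}\bZ\cap[0,T].
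$$

Given $t,m,n$, put $l=\min(m,n)$ and let $t'$ be the first point of
$4^{-l}\bZ$ with $t'\geq t$. For $1\leq j\leq l$ we have
$\omega_{j}(w^{n},t)\leq2\omega_{j-1}(w,t')$. For $n<j\leq m$, estimating
the slope of $w^{n}$ gives
$\omega_{j}(w^{n},t)\leq2^{n+1-j}\omega_{n-1}(w,t')$. Thus
$\sum_{j=1}^{m}\omega_{j}(w^{n},t)\leq4(K_{1}m+\Lambda_{1})$. The lemma is
proved.

In the rest of this section and in Sections \ref{S4} and \ref{S5}, $W$ is
piecewise linear and satisfies \eqref{path}, and $F$ is smooth. At the
nodes of $W$, derivatives in $t$ are left derivatives.

Put $\cH(t,x,p)=H^{k}(p,x)\dot W^{k}_{t}$. The characteristics of
$\partial_{t}u=\cH(t,x,Du)$ are defined by
\begin{equation}\label{char}
\dot x=-\cH_{p},\qquad\dot p=\cH_{x},\qquad\dot u=\cH-p\cdot\cH_{p}.
\end{equation}
Fix an initial time $s$. Let $(Y,P,Z)$ be the position at time $s$ of the
characteristic that passes through $(x,p,u)$ at time $t$. Then
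$$
(Y,P)=\Psi_{s,t}(x,p),\qquad Z=u+\zeta_{s,t}(x,p).
$$
Put $\Phi_{s,t}=\Psi_{s,t}^{-1}$. Every function $\Theta$ of $(Y,P,Z)$ is a
first integral, that is,
\begin{equation}\label{first}
\Theta_{t}-\cH_{p}\cdot\Theta_{x}+\cH_{x}\cdot\Theta_{p}
+(\cH-p\cdot\cH_{p})\Theta_{u}=0.
\end{equation}
The Lie derivative of the form $du-p\cdot dx$ along \eqref{char} is zero.
Hence, for fixed $t$,
\begin{equation}\label{contact}
dZ-P\cdot dY=du-p\cdot dx.
\end{equation}

We use the standard estimates for flows driven by rough paths
\cite[Chapters 10 and 11]{FV}, applied to \eqref{char} with $H$ cut off for
large $|p|$. They read as follows. Given $\beta\in(1/3,1/2)$ and $L$, there
are $\tau_{0}\in(0,1]$ and $\Gamma\geq1$ such that for
$t,t'\in[s,s+\tau_{0}]$
\begin{multline}\label{flow1}
\|Y-x-H^{k}_{p}(W^{k}_{t}-W^{k}_{s})\|_{C^{3}}\\
+\|P-p+H^{k}_{x}(W^{k}_{t}-W^{k}_{s})\|_{C^{3}}\leq\Gamma(t-s)^{2\beta},
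\end{multline}
\begin{equation}\label{flow2}
\|\Psi_{s,t}-\Psi_{s,t'}\|_{C^{3}}+\|\Phi_{s,t}-\Phi_{s,t'}\|_{C^{3}}
+\|\zeta_{s,t}-\zeta_{s,t'}\|_{C^{3}}\leq\Gamma|t-t'|^{\beta}.
\end{equation}
The norms are taken over $\bT^{d}\times\{|p|\leq L+1\}$. The constants
depend only on $d,d_{1},\beta,\Lambda(\beta),L$, and bounds for finitely
many derivatives of $H$ on $\{|p|\leq L+2\}$. The same holds for
derivatives of any order. For $W=w^{n}$ and almost every $\omega$, the maps
$\Psi,\Phi,\zeta$ converge as $n\to\infty$, with all derivatives in
$(x,p)$, uniformly in $s,t$.

Let $u$ be a smooth solution of \eqref{det}. Put
$a^{ij}=F_{M_{ij}}(D^{2}u,Du,x)$ and
$$
\cL=\partial_{t}-a^{ij}D_{ij}-(F_{p}+\cH_{p})\cdot D.
$$
We evaluate first integrals at $(t,x,Du(t,x),u(t,x))$ without changing
notation. Subscripts denote partial derivatives before this substitution,
while $D$ and $\cL$ act after it. Equation \eqref{det} and its derivative
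give
$$
\cL x=-F_{p}-\cH_{p},\qquad\cL Du=F_{x}+\cH_{x},
$$
$$
\cL u=F+\cH-a^{ij}D_{ij}u-p\cdot(F_{p}+\cH_{p}).
$$
Let $\Theta$ be a first integral with constant $\Theta_{u}$. By the chain
rule and \eqref{first}, all terms containing $\dot W$ cancel, and
\begin{multline}\label{key}
\cL\Theta=-\Theta_{x}\cdot F_{p}+\Theta_{p}\cdot F_{x}
+\Theta_{u}(F-a^{ij}D_{ij}u-p\cdot F_{p})\\
-a^{ij}\big(\Theta_{x^{i}x^{j}}+2\Theta_{x^{i}p_{l}}D_{lj}u
+\Theta_{p_{l}p_{m}}D_{li}u\,D_{mj}u\big).
\end{multline}

\begin{lemma}\label{lip}
Let Assumptions \ref{A1} and \ref{A2} hold, and let $u$ be a smooth
solution of \eqref{det} on $[0,T']$, $T'\leq T$. Then
$$
|Du|\leq L,\qquad|u(t,x)-u(s,x)|\leq N|t-s|^{2/5}.
$$
The constants $L,N$ depend only on $d,d_{1},T,\Lambda(2/5)$,
$\sup|Du(0,\cdot)|$, $H$, and the constants in the assumptions. In case (a)
one can take $L=\sup|Du(0,\cdot)|$.
\end{lemma}

Proof. Take $\beta=2/5$ and $\Theta=|P|^{2}$. In case (a) we have $P=p$,
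and \eqref{key} gives $\cL\Theta\leq0$, which proves the bound on $Du$.

In case (b), fix $p_{0}$ and put $\lambda=\langle p_{0}\rangle$. The
derivatives of $\lambda^{-1}H^{k}(\lambda p,x)$ on
$\{|p-p_{0}/\lambda|\leq1/2\}$ are bounded uniformly in $p_{0}$. Apply
\eqref{flow2} to these Hamiltonians, cut off outside this ball. We find
that, for any $\varepsilon>0$ and all sufficiently small $t-s$, uniformly
in $p$,
$$
|D^{l}_{p}D^{m}_{x}(P-p)|\leq\varepsilon\jp^{1-l},\quad l+m\leq2.
$$
For small $\varepsilon$ this implies $\Theta_{pp}\geq I$ and
$$
|\Theta_{p}|+|\Theta_{xp}|\leq N\jp,\qquad
|\Theta_{x}|+|\Theta_{xx}|\leq N\jp^{2}\leq N(1+\Theta).
$$
By \eqref{key},
$$
\cL\Theta\leq N\jp^{2}+N\jp|D^{2}u|-\delta|D^{2}u|^{2}\leq N(1+\Theta).
$$
By the maximum principle, $\sup\langle Du\rangle$ grows at most by a fixed
factor on each time interval of a fixed length. This proves the first
assertion.

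To prove the second one we may assume that $t-s>0$ is small. Let $\chi$ be
the mollification of $u(s,\cdot)$ at scale $\rho=N_{1}(t-s)^{\beta}$. Then
$|\chi-u(s,\cdot)|\leq L\rho$, $|D\chi|\leq L$, and
$|D^{2}\chi|\leq N/\rho$. If $N_{1}$ is large, \eqref{flow2} shows that the
method of characteristics gives a smooth solution $\bar\chi$ of
$\partial_{t}\bar\chi=\cH(t,x,D\bar\chi)$ on $[s,t]$ with initial value
$\chi$, and
$$
|\bar\chi-\chi|\leq N\rho,\qquad|D^{2}\bar\chi|\leq N/\rho.
$$
At a spatial maximum of $u-\bar\chi$ the gradients coincide. So there
$\partial_{t}(u-\bar\chi)\leq F(D^{2}\bar\chi,Du,x)\leq N/\rho$. The minima
are treated similarly. Hence
$|u(t,x)-u(s,x)|\leq N\rho+N(t-s)/\rho\leq N(t-s)^{\beta}$. The lemma is
proved.

\mysection{H\"older continuity of the gradient}\label{S4}

Here we work under the hypotheses of Theorem \ref{T2} (i). The following
lemma is the main step of the article.

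\begin{lemma}\label{decay}
There are $R,A\geq1$ and $\eta\in(0,1/4]$, depending only on $d$, $d_{1}$,
$\delta$, $K$, $L$, $H$, $K_{0}$, and $r_{0}>0$, depending also on
$\Lambda(2/5)$, with the following property. Let $r\leq r_{0}$,
$r^{2}\leq t_{0}\leq T'$, $x_{0}\in\bR^{d}$, and
$$
\osc_{[t_{0}-r^{2},t_{0}]}W\leq2K_{0}r.
$$
Then for $C_{r}=[t_{0}-r^{2},t_{0}]\times\{|x-x_{0}|\leq Rr\}$ we have
$$
\osc_{C_{r/2}}Du\leq(1-\eta)\osc_{C_{r}}Du+\eta Ar.
$$
\end{lemma}

Proof. We may assume that $x_{0}=0$. We use the first integrals with
initial time $s=t_{0}-r^{2}$. By \eqref{flow1} with $\beta=2/5$, for
$r_{0}$ small enough and $t\in[s,t_{0}]$,
\begin{equation}\label{good}
\|Y-x\|_{C^{2}}+\|P-p\|_{C^{2}}\leq N_{0}r.
\end{equation}
Here $N_{0}$, and the constants $N$ below, depend only on the parameters
allowed for $R$. Set $R=16(N_{0}+1)$.

Let $\ell$ and $\ell'$ be the oscillations of $Du$ on $C_{r}$ and
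$C_{r/2}$. If $\ell\leq Ar$, there is nothing to prove. We therefore assume
that
$$
\varepsilon:=r/\ell<1/A,\qquad\ell'>(1-\eta)\ell,
$$
and derive a contradiction for suitable $A$ and $\eta$. Note that
$r\leq2L\varepsilon$.

{\em Step 1. Normalization\/}. Choose values $p',p''$ of $Du$ on $C_{r/2}$
with $|p'-p''|=\ell'$. Put $n=(p'-p'')/\ell'$, $e=p''+\ell n$, and
$$
v(t,x)=(r\ell)^{-1}\big[u(s+r^{2}t,rx)-re\cdot x\big],\qquad
(t,x)\in C:=[0,1]\times\{|x|\leq R\}.
$$
We write $\xi$ for the gradient variable of $v$. Since $|Du-p''|\leq\ell$
on $C_{r}$, we have $|Dv+n|\leq1$ on $C$. Hence the function
$\varphi(\xi)=|\xi|^{2}+3n\cdot\xi$ satisfies
\begin{equation}\label{phi}
\varphi(Dv)\leq-|Dv|^{2}/2\quad\text{on }C.
\end{equation}
The value $p'$ corresponds to a point $(t',x')$ with $t'\geq3/4$ and
$|x'|\leq R/2$. At this point $Dv=-(1-\ell'/\ell)n$, so that
\begin{equation}\label{near}
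\varphi(Dv(t',x'))\geq-3\eta.
\end{equation}

The function $v$ satisfies an equation of type \eqref{det} with
$$
\tilde F(M,\xi,x)=(r/\ell)F(\ell M/r,e+\ell\xi,rx)
$$
in place of $F$. The ellipticity constant is the same. With $m=|D^{2}v|$,
we have along $v$
\begin{equation}\label{Ft}
|\tilde F|+|\tilde F_{\xi}|\leq N(\varepsilon+m),\qquad
|\tilde F_{x}|\leq N\varepsilon(1+m).
\end{equation}
From now on $a^{ij}$ and $\cL$ refer to this equation. Its first integrals
are
$$
y=Y/r,\qquad\pi=(P-e)/\ell,\qquad V=(Z-e\cdot Y)/(r\ell).
$$
At $t=0$ they equal $x,\xi,v$. By \eqref{good},
$$
|y-x|\leq N_{0},\quad|y_{\xi}|+|y_{\xi\xi}|\leq N,\quad
|y_{x}-I|+|y_{xx}|+|y_{x\xi}|\leq N\varepsilon,
$$
and $\pi-\xi$ with its derivatives up to the second order is bounded by
$N\varepsilon$. By \eqref{contact}, $dV=\pi\cdot dy+dv-\xi\cdot dx$. Thus
$V_{v}=1$, $V_{x}=\pi\cdot y_{x}-\xi$, and $V_{\xi}=\pi\cdot y_{\xi}$,
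whence
$$
|V_{x}|+|V_{xx}|+|V_{x\xi}|\leq N\varepsilon,\qquad
|V_{\xi}|+|V_{\xi\xi}|\leq N.
$$
Moreover, $D_{i}V=\pi\cdot D_{i}y$ along $v$. Now \eqref{key} and
\eqref{Ft} give, on $C$,
\begin{equation}\label{ests}
\begin{gathered}
|\cL\pi|\leq N\varepsilon(1+m^{2}),\qquad
|D\pi-D^{2}v|\leq N\varepsilon(1+m),\\
|\cL y|+|\cL V|\leq N(\varepsilon+m+m^{2}),\\
|Dy-I|\leq N(\varepsilon+m),\qquad|DV|\leq N|\pi|(1+m).
\end{gathered}
\end{equation}
Also, by \eqref{phi},
\begin{equation}\label{phipi}
\varphi(\pi)\leq-|\pi|^{2}/2+N\varepsilon.
\end{equation}

{\em Step 2. A barrier\/}. Put $\theta=1/7$ and take $y_{1}$ with
$|y_{1}|\leq1$. Fix a smooth nondecreasing function $\varrho(t)$ with
$\varrho(0)=\theta$ and $\varrho(t)=3R/4$ for $t\geq3/4$. Let
$$
k(t,y)=\big(1-|y-y_{1}|^{2}/\varrho^{2}(t)\big)_{+}.
$$
For any symmetric matrix $a$ with $\delta I\leq a\leq\delta^{-1}I$,
$$
e^{bt}(\partial_{t}-a^{ij}\partial_{y^{i}y^{j}})(e^{-bt}k^{3})
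\leq k\big(-bk^{2}+Nk-N^{-1}(1-k)\big).
$$
We fix $b$ so large that the right-hand side is nonpositive, and set
$$
c=\tfrac13e^{-b}(7/16)^{3},\qquad\psi(t,y)=e^{-bt}k^{3}-c(1+t).
$$
Then $\psi$ has bounded continuous derivatives
$\psi_{t},\psi_{y},\psi_{yy}$, and
\begin{equation}\label{bar}
\psi\leq1-c,\qquad\psi_{t}-a^{ij}\psi_{y^{i}y^{j}}\leq-c.
\end{equation}
If $|x|=R$, then $|y-y_{1}|\geq15R/16$, so that $\psi(t,y)\leq-c$. At the
point $(t',x')$ we have $|y-y_{1}|\leq9R/16$, so that $\psi(t',y)\geq c$.

{\em Step 3. The function $v(0,\cdot)$ is nearly constant\/}. Let $V_{0}$
be the value of $V$ at $(t',x')$. We claim that, for suitable $A$ and
$\eta$,
\begin{equation}\label{flat}
|v(0,y_{1})-V_{0}|\leq3\theta\quad\text{whenever }|y_{1}|\leq1.
\end{equation}
Suppose that this fails for some $y_{1}$. For a small $\lambda>0$, to be
chosen in terms of $N$, $\delta$, and $c$, take $A=\lambda^{-2}$ and
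$\eta=c\lambda/6$. On $C$ consider the function
$$
U=\varphi(\pi)+\lambda\psi(t,y)-\lambda\theta^{-2}(V-V_{0})^{2}.
$$

At $t=0$ we have $U<0$. Indeed, $\varphi(\pi)\leq0$ there by \eqref{phi}.
If $|x-y_{1}|\geq\theta$, then $\psi=-c$. If $|x-y_{1}|<\theta$, then
$|v(0,x)-V_{0}|\geq\theta$, because $|Dv|\leq2$.

For $|x|=R$ we have $U\leq N\lambda^{2}-c\lambda<0$, if $\lambda$ is small.
On the other hand, by \eqref{near},
$$
U(t',x')\geq-3\eta-N\lambda^{2}+c\lambda>0.
$$
Consequently, there is a first time $t\in(0,1]$ at which the maximum of
$U(t,\cdot)$ equals zero, and this maximum is attained at an interior
point. At this point $DU=0$, $D^{2}U\leq0$, and $\partial_{t}U\geq0$. Hence
$\cL U\geq0$, however large $\dot W$ may be.

Since $U=0$ at this point, \eqref{phipi} and \eqref{bar} imply that
$$
|\pi|^{2}\leq N\lambda,\qquad|V-V_{0}|\leq N.
$$
By the chain rule, \eqref{ests}, and \eqref{bar}, at the same point
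$$
\cL\varphi(\pi)=\varphi_{\xi}(\pi)\cdot\cL\pi-2a^{ij}D_{i}\pi\cdot D_{j}\pi
\leq-\delta m^{2}+N\varepsilon(1+m^{2}),
$$
$$
\cL\psi(t,y)\leq-c+N(\varepsilon+m+m^{2}),
$$
$$
|\cL(V-V_{0})^{2}|\leq N(\varepsilon+m+m^{2})+N\lambda(1+m^{2}).
$$
As $\varepsilon\leq\lambda^{2}$, for small $\lambda$ we obtain
$$
\cL U\leq-c\lambda+N\lambda^{2}+N\lambda m-(\delta-N\lambda)m^{2}
\leq-c\lambda+N\lambda^{2}<0.
$$
This contradiction proves \eqref{flat}. The choice of $\lambda$ does not
depend on $y_{1}$, $p'$, or $p''$.

{\em Step 4. Conclusion\/}. By \eqref{flat}, the oscillation of
$u(s,x)-e\cdot x$ on $\{|x|\leq r\}$ is at most $6\theta r\ell$.
Interchanging $p'$ and $p''$, we get the same bound with
$\hat e=p'-\ell n$ in place of $e$. Hence
$2r|e-\hat e|\leq12\theta r\ell<2r\ell$. But
$|e-\hat e|=2\ell-\ell'\geq\ell$. The lemma is proved.

{\bf Proof of Theorem \ref{T2} (i)}. Fix $t_{0}\in[s,T']$ and $x_{0}$, and
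take $j_{0}\geq1$ with $2^{-j_{0}}\leq\min(r_{0},s^{1/2})$. For
$j\geq j_{0}$ put
$$
o_{j}=\osc_{C_{2^{-j}}}Du+A2^{-j}.
$$
This sequence is decreasing. If $\omega_{j}(W,t_{0})\leq2K_{0}$, then Lemma
\ref{decay} and the inequality $\eta\leq1/4$ give
$o_{j+1}\leq(1-\eta)o_{j}$. By \eqref{path}, the number of $j\leq m$ with
$\omega_{j}(W,t_{0})>2K_{0}$ is at most $(m+\Lambda_{0})/2$. Therefore
$o_{m}\leq N(1-\eta)^{m/2}$, uniformly in $(t_{0},x_{0})$. This is the
assertion, with $2^{-\gamma}=(1-\eta)^{1/2}$.

\mysection{Estimates of the second-order derivatives}\label{S5}

Once the gradient is H\"older continuous, the problem becomes subcritical.
On a short time interval we remove the noise by a contact transformation,
and then apply a perturbation argument.

Let $Q_{R}(t_{0},y_{0})=(t_{0}-R^{2},t_{0}]\times\{|y-y_{0}|<R\}$, and let
$\rho=|y-y_{0}|+|t-t_{0}|^{1/2}$ be the distance to the vertex. We use the
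Evans--Krylov theorem in the following pointwise form (see \cite{Wa}, and
\cite{Ca} for the elliptic case).

\begin{lemma}\label{EK}
There are $\alpha\in(0,1/2)$ and $N$, depending only on $d$ and $\delta$,
with the following property. Let $G$ be a convex function on $\bS$ with
$G(0)=0$ that satisfies the ellipticity condition in \eqref{ell} with
$\delta/2$ in place of $\delta$. Let $v\in C^{1,2}$ satisfy
$\partial_{t}v=G(D^{2}v)+f$ in $Q_{R}=Q_{R}(t_{0},y_{0})$, where
$|f|\leq B\rho^{\alpha}$. Suppose that $v,\partial_{t}v,Dv,D^{2}v$ vanish
at $(t_{0},y_{0})$. Then
$$
|v|\leq N\big(R^{-2-\alpha}\sup_{Q_{R}}|v|+B\big)\rho^{2+\alpha}
\quad\text{in }Q_{R}.
$$
\end{lemma}

Assume the hypotheses of Theorem \ref{T2} (ii) and fix
$\beta\in(1/3,1/2)$. Suppose that on a time interval
$I=[s,s+r^{2}]\subset[0,T']$, $r^{2}\leq\tau_{0}$, we have
\begin{equation}\label{small}
|D^{2}u|\leq\mu,\quad\text{where}\quad\mu\geq1,\quad
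\kappa\mu\leq\varepsilon_{0},\quad\kappa:=\Gamma r^{2\beta}.
\end{equation}
Here $\varepsilon_{0}=\varepsilon_{0}(d,\delta,K,L)\in(0,1)$ is a small
constant. Observe that $\mu r\leq1$. Until the end of the proof of Lemma
\ref{local}, the constants $N$ depend only on $d,\delta,K,L$.

By \eqref{flow2}, the Jacobian matrix of the map
$x\to Y(t,x,Du(t,x))$ is $I+O(\varepsilon_{0})$ (here $I$ is the unit
matrix). This map commutes with integer shifts, so it is a diffeomorphism
of $\bT^{d}$. We define $z$ by
\begin{equation}\label{defz}
z\big(t,Y(t,x,Du)\big)=u+\zeta_{s,t}(x,Du),\qquad
\text{so that}\quad z(s,\cdot)=u(s,\cdot).
\end{equation}
By \eqref{contact}, $Dz(t,Y)=P$. Differentiating this relation we find that
$|D^{2}z|\leq2\mu$ if $\varepsilon_{0}$ is small. Next, \eqref{contact} and
\eqref{first} imply that $Z_{p}-P\cdot Y_{p}=0$ and
$Z_{t}-P\cdot Y_{t}=-\cH$. Differentiating \eqref{defz} in $t$ we obtain
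\begin{equation}\label{zt}
\partial_{t}z(t,Y)=\partial_{t}u-\cH=F(D^{2}u,Du,x).
\end{equation}

Write $(x,p)=\Phi_{s,t}(y,q)$. For $X\in\bS$, $|X|\leq2\mu$, let
$\cT(t,y,q,X)$ be the symmetric part of
$(p_{y}+p_{q}X)(x_{y}+x_{q}X)^{-1}$. At corresponding points
\begin{equation}\label{back}
(x,Du)=\Phi_{s,t}(y,Dz),\qquad D^{2}u=\cT(t,y,Dz,D^{2}z).
\end{equation}
The Jacobian matrix of $\Phi_{s,t}$ differs from the unit matrix by at most
$N\kappa$. Hence
\begin{equation}\label{Tder}
|\cT_{X}-\mathrm{id}|\leq N\kappa\mu\leq N\varepsilon_{0},\qquad
|\cT_{XX}|\leq N\kappa.
\end{equation}
By \eqref{zt} and \eqref{back}, $z$ satisfies
\begin{equation}\label{zeq}
\partial_{t}z=F\big(\cT(t,y,Dz,D^{2}z),\,p(t,y,Dz),\,x(t,y,Dz)\big).
\end{equation}
This equation does not contain $\dot W$. By \eqref{Tder}, for small
$\varepsilon_{0}$ it is uniformly parabolic on $\{|D^{2}z|\leq2\mu\}$, with
constant $\delta/2$. It need not be convex.

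\begin{lemma}\label{local}
Under condition \eqref{small}, for $t,t'\in[s+r^{2}/2,s+r^{2}]$ and all
$y,y'$,
$$
|D^{2}z(t,y)-D^{2}z(t',y')|\leq N\mu r^{-\alpha}
(|y-y'|+|t-t'|^{1/2})^{\alpha}.
$$
\end{lemma}

Proof. Take a point $(t_{0},y_{0})$ with $t_{0}\in(s,s+r^{2}]$. Put
$h=(t_{0}-s)^{1/2}$ and $Q=Q_{h/2}(t_{0},y_{0})$. Let $v$ be the difference
between $z$ and its Taylor polynomial of parabolic degree two at
$(t_{0},y_{0})$. Set
$$
J=\sup_{t_{0},y_{0}}\ \sup_{Q}\ h^{\alpha}\rho^{-2-\alpha}|v|.
$$
This number is finite, because $\partial_{t}z$ and $D^{2}z$ are Lipschitz
continuous. We claim that, with $X_{0}=D^{2}z(t_{0},y_{0})$,
\begin{equation}\label{camp}
|D^{2}z-X_{0}|\leq N(J+\mu)(\rho/h)^{\alpha}\quad\text{in }Q.
\end{equation}
If $(t,y)\in Q$ and $\rho\leq h/8$, this follows by comparing the Taylor
polynomials at $(t,y)$ and $(t_{0},y_{0})$ on $Q_{\rho}(t,y)$. For larger
$\rho$ it follows from $|D^{2}z|\leq2\mu$. So it suffices to prove that
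$J\leq N\mu$.

Since $|\partial_{t}z|+|D^{2}z|\leq N\mu$, interpolation shows that in $Q$
$$
|v|\leq N\mu h^{2},\qquad|Dz-Dz(t_{0},y_{0})|\leq N\mu\rho\leq N\rho/r.
$$
By \eqref{flow2}, the increments in $Q$ of $\Phi_{s,t}(y,Dz)$ and of the
Jacobian matrix of $\Phi_{s,t}$ at $(y,Dz)$ are therefore bounded by
$N(\rho/r)^{2\beta}$ and $N\kappa(\rho/r)^{2\beta}$, respectively. Let
$\cT^{0}(X)$ be the value of $\cT$ with $t,y,q$ frozen at the vertex. For
$|X|\leq2\mu$ we get
$$
|\cT(t,y,Dz,X)-\cT^{0}(X)|\leq N\mu^{2}\kappa(\rho/r)^{2\beta}
\leq N\mu(\rho/r)^{2\beta}.
$$

Let $(x_{0},p_{0})$ be the value of $(x,p)$ at the vertex. For $B\in\bS$
define
$$
G(B)=F\big(\cT^{0}(X_{0})+\cT^{0}_{X}(X_{0})B,p_{0},x_{0}\big)
-F\big(\cT^{0}(X_{0}),p_{0},x_{0}\big).
$$
This function is convex, since $F$ is composed with an affine map. By
\eqref{Tder}, it is elliptic with constant $\delta/2$. By \eqref{zeq},
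$\partial_{t}v=G(D^{2}v)+f$, where, in view of the above estimates and
\eqref{Tder},
$$
|f|\leq N\mu(\rho/r)^{2\beta}+N\kappa|D^{2}z-X_{0}|^{2}.
$$
Now $\kappa|D^{2}z-X_{0}|\leq4\varepsilon_{0}$, $h\leq r$, and
$\alpha<2\beta$. So \eqref{camp} gives
$|f|\leq N(\mu+\varepsilon_{0}J)(\rho/h)^{\alpha}$. Lemma \ref{EK} yields
$J\leq N(\mu+\varepsilon_{0}J)$. We choose $\varepsilon_{0}$ so that
$N\varepsilon_{0}\leq1/2$. The lemma is proved.

{\bf Proof of Theorem \ref{T2} (ii)}. Now the constants $N$ may depend on
all the parameters in the theorem. Fix $t_{1}\in(0,T')$. By assertion (i),
$Du$ is $\gamma$-H\"older continuous for $t\geq t_{1}$. Choose $\beta$ so
that $2\beta>1-\gamma$.

Let $t\in(t_{1},T']$ be a point at which
$(t-t_{1})\sup_{x}|D^{2}u(t,x)|$ attains its maximum, and put
$\mu=2\sup_{x}|D^{2}u(t,x)|$. Then $|D^{2}u|\leq\mu$ on
$[(t+t_{1})/2,t]$. We want to bound $(t-t_{1})\mu$, so we may assume that
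$\mu$ is large. Define $r$ by $\Gamma r^{2\beta}\mu=\varepsilon_{0}$. If
$r^{2}>(t-t_{1})/2$, then $\mu\leq N(t-t_{1})^{-\beta}$, and we are done.

Otherwise \eqref{small} holds on $[t-r^{2},t]$. Since $Dz(t,Y)=P$, the
oscillation of $Dz(t,\cdot)$ on any ball of radius $r$ is at most
$Nr^{\gamma}$. By Lemma \ref{local} and interpolation on balls of radius
$\theta r$, $0<\theta<1$,
$$
\sup_{y}|D^{2}z(t,y)|\leq N\theta^{\alpha}\mu+N\theta^{-1}r^{\gamma-1}.
$$
By \eqref{back}, $\mu\leq N(1+\sup_{y}|D^{2}z(t,y)|)$. Taking $\theta$
small, we find that
$$
\mu\leq Nr^{\gamma-1}\leq N\mu^{(1-\gamma)/(2\beta)}.
$$
The exponent is less than one, and hence $\mu\leq N$.

Thus $|D^{2}u|\leq N$ for $t\geq2t_{1}$. Therefore \eqref{small} holds with
fixed $\mu$ and $r$, $r^{2}\leq t_{1}$, on every interval of length $r^{2}$
in $[2t_{1},T']$. Lemma \ref{local} and \eqref{back} show that $D^{2}u$ is
$\alpha$-H\"older continuous in $x$ for $t\geq3t_{1}$. If $y$ is fixed and
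time changes by $\tau$, then by \eqref{flow2} the point $x$ in \eqref{back}
moves by at most $N\tau^{\beta}$, and the value of $D^{2}u$ at this moving
point changes by at most $N\tau^{\alpha/2}$. So $D^{2}u$ is H\"older
continuous in $t$ with exponent $\alpha\beta>\alpha/3$. Since $t_{1}$ is
arbitrary, the theorem is proved.

\mysection{Proof of Theorem \protect\ref{T1}}\label{S6}

Uniqueness follows from Lemma \ref{uniq}. We construct the solution in
three steps.

{\em Step 1. Approximations\/}. Let $F^{n}$ and $u^{n}_{0}$ be
mollifications of $F$ and $u_{0}$ with nonrandom radii tending to zero. The
functions $F^{n}$ satisfy Assumptions \ref{A1} and \ref{A2} with constants
independent of $n$. Fix an $\omega$ for which the conclusion of Lemma
\ref{sqrt} holds and the flows converge.

On each interval of linearity of $w^{n}$, equation \eqref{det} with
$F^{n}$ and $w^{n}$ is a smooth strictly parabolic equation on a compact
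manifold. For smooth data it has a smooth solution for a short time, and
this solution continues as long as its $C^{2+\alpha}$ norm stays bounded
(see \cite[Chapter 8]{Lu}). By Lemma \ref{lip} and Theorem \ref{T2}, we
obtain a smooth solution $u^{n}$ on $[0,T]$ with initial value $u^{n}_{0}$,
and the estimates of these two results hold uniformly in $n$.

Hence every subsequence has a further subsequence that converges uniformly
on $[0,T]\times\bT^{d}$, and with two derivatives in $x$ on each
$[s,T]\times\bT^{d}$, $s>0$. Every limit has initial value $u_{0}$ and the
properties stated in (ii).

{\em Step 2. The limit is unique\/}. Let $u$ and $v$ be two limits for the
same $\omega$, and let $s_{0}>0$. There are $\mu$ and $r$ such that
\eqref{small} holds for all $u^{n}$ on every interval
$[s,s+r^{2}]\subset[s_{0},T]$. Since the flows converge, we can pass to the
limit in \eqref{defz}--\eqref{zeq}. We obtain two functions $z^{u},z^{v}$
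of class $C^{1,2}$, which solve the same parabolic equation \eqref{zeq},
built from the limiting flow. By the classical maximum principle,
$\max_{y}(z^{u}-z^{v})$ is nonincreasing on $[s,s+r^{2}]$.

At a maximum point $x$ of $(u-v)(t,\cdot)$ we have $Du=Dv$. So $Y$ and
$\zeta$ in \eqref{defz} are the same for $u$ and $v$, and
$(u-v)(t,x)=(z^{u}-z^{v})(t,Y)$. It follows that for $t\in[s,s+r^{2}]$
$$
\max(u-v)(t,\cdot)\leq\max(z^{u}-z^{v})(t,\cdot)\leq\max(u-v)(s,\cdot).
$$
Thus $\max(u-v)$ is nonincreasing on $(0,T]$, and it vanishes at $t=0$. By
symmetry, $u=v$.

Consequently, almost surely the whole sequence $u^{n}$ converges to a limit
$u$. This limit is adapted, because it is continuous and $u^{n}(t,\cdot)$
is $\cF_{t+4^{-n}}$-measurable.

The above argument works for any mollification radii tending to zero, even
if they depend on $\omega$, and always leads to the same $u$. If we fix $n$
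and let only the radius go to zero, the same estimates give a classical
solution of \eqref{det} with the original $F$ and $u_{0}$. It is unique by
the maximum principle. These two observations prove (iv).

If $F$ is smooth, then the right-hand side of \eqref{zeq} is smooth in
$(y,Dz,D^{2}z)$, and its derivatives are H\"older continuous in $t$. By
Lemma \ref{local}, $D^{2}z^{u}$ is locally H\"older continuous for $t>s$.
Difference quotients in $y$ and the linear Schauder estimates show that
$z^{u}$ is smooth in $y$. By \eqref{back}, $u$ is smooth in $x$. This
proves (iii).

{\em Step 3. The limit satisfies \eqref{ito}\/}. Take $\beta<1/2$ with
$\beta(2+\alpha)>1$. Let $h=4^{-n}$, let $s\geq s_{0}>0$ be a node of
$w^{n}$, and let $t\in[s,s+h]$, where $n$ is large. The constants below are
independent of $n$ and $s$.

Let $z$ be the transform \eqref{defz} of $u^{n}$ with initial time $s$. By
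Theorem \ref{T2} and \eqref{zt}, the functions $D^{2}z$ and
$\partial_{t}z$ are uniformly $\alpha$-H\"older continuous in $y$. So
$f=z(t,\cdot)-z(s,\cdot)$ satisfies $[f]_{\alpha}\leq Nh$ and
$[D^{2}f]_{\alpha}\leq N$. Central differences with step $h^{1/2}$ give
$|Df|\leq Nh^{(1+\alpha)/2}$. Since $P=Dz(t,Y)$ and
$|Y-x|\leq Nh^{\beta}$, we get
$$
P=Du^{n}(s,x)+D^{2}u^{n}(s,x)(Y-x)+O(h^{\beta(1+\alpha)}).
$$
Here $Y$ and $P$ are evaluated at $(t,x,Du^{n}(t,x))$. In particular,
$Du^{n}(t,x)-Du^{n}(s,x)=O(h^{\beta})$. Now \eqref{flow1} yields
$$
Du^{n}(t,x)-Du^{n}(s,x)=D\big[H^{l}(Du^{n}(s,x),x)\big]
(w^{n,l}_{t}-w^{n,l}_{s})+O(h^{\beta(1+\alpha)}).
$$
Put $\Delta w=w_{s+h}-w_{s}$ and
$$
c^{kl}_{n}=H^{k}_{p}(Du^{n},x)\cdot D\big[H^{l}(Du^{n},x)\big].
$$
Since $w^{n}$ is linear on $[s,s+h]$, we conclude that
\begin{multline*}
\int_{s}^{s+h}H^{k}(Du^{n},x)\,dw^{n,k}_{t}
=H^{k}(Du^{n}(s,x),x)\,\Delta w^{k}\\
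+\tfrac12c^{kl}_{n}(s,x)\,\Delta w^{k}\Delta w^{l}+O(h^{\beta(2+\alpha)}).
\end{multline*}

Sum these relations over the nodes in an interval with dyadic endpoints in
$[s_{0},T]$. The sum of the errors tends to zero almost surely, because
$\beta(2+\alpha)>1$. At each node $s$, the function $u^{n}(s,\cdot)$ is
$\cF_{s}$-measurable, and $Du^{n}\to Du$, $D^{2}u^{n}\to D^{2}u$ uniformly
on $[s_{0},T]\times\bT^{d}$. Hence the sums of the first and of the second
terms converge in probability to
$$
\int H^{k}(Du,x)\,dw^{k}_{t}\qquad\text{and}\qquad
\frac12\int H^{k}_{p}(Du,x)\cdot D\big[H^{k}(Du,x)\big]\,dt,
$$
respectively. Also $F^{n}(D^{2}u^{n},Du^{n},x)\to F(D^{2}u,Du,x)$ uniformly
on $[s_{0},T]\times\bT^{d}$. Passing to the limit in the integrated form of
\eqref{det}, we obtain \eqref{ito} between dyadic times, and then between
all positive times by continuity. The theorem is proved.

\end{document}
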